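\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\g}{\mathrm{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CH}{\mathbf{CH}^2}
\newcommand{\Ric}{\operatorname{Ric}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Negatively curved and Einstein $4$-manifolds with $\chi<3|\tau|$]{Negatively curved and Einstein $4$-manifolds \\ beyond the Miyaoka--Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed negatively curved $4$-manifolds that violate the Miyaoka--Yau inequality $\chi\geq 3|\tau|$. They also carry Einstein metrics, and their pinching can be taken arbitrarily close to $1/4$. Consequently, the pinching constant in Ville's theorem is optimal, and the inequality fails for aspherical Einstein $4$-manifolds.
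\end{abstract}

\section{\textbf{Introduction}}
\noindent Let $X$ be a closed oriented $4$-manifold with Euler characteristic $\chi$ and signature $\tau$. Compact quotients of the complex hyperbolic plane $\CH$ have $\chi=3\tau$. By the theorem of Miyaoka and Yau \cite{Miy77,Yau77}, they maximize $\tau/\chi$ among complex surfaces of general type. The inequality
\begin{equation}\label{eqn:MY}
\chi(X)\ \geq\ 3|\tau(X)|
\end{equation}
also appears where there is no complex structure. Ville \cite{Vil85} proved it whenever the sectional curvature satisfies $-4\leq K\leq -1$. LeBrun \cite{LeB95} obtained $\chi\geq3\tau$ for Einstein manifolds with an almost complex structure of non-zero Seiberg--Witten invariant, and Kotschick \cite{Kot98} deduced \eqref{eqn:MY} for Einstein surface bundles over surfaces. Recently, Broder--Lafuente \cite{BL26} and Li--Sun \cite{LS26} established it for simply connected Einstein manifolds with an isometric two-torus action.

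The $K3$ surface shows that the Einstein condition alone does not give \eqref{eqn:MY}. This leaves the problem of whether complex hyperbolic surfaces maximize $|\tau|/\chi$ among negatively curved $4$-manifolds, or among aspherical Einstein $4$-manifolds (cf. \cite{ADL23,BKM21}). The known upper bounds are weaker. For Einstein metrics there is the Hitchin--Thorpe inequality $2\chi\geq3|\tau|$ \cite{Hit74}. For $\delta$-pinched metrics, Bettiol--Kummer--Mendes \cite{BKM21} give an explicit bound on $|\tau|/\chi$, which equals $1/3$ at $\delta=1/4$ and grows as $\delta$ decreases. In the other direction, Capovilla \cite{Cap25} found aspherical $4$-manifolds with $\chi=\tau>0$, and these admit no Einstein metric. To our knowledge, no aspherical counterexample to \eqref{eqn:MY} was known to be either negatively curved or Einstein.

We answer both questions in the negative.

\begin{theorem}\label{thm:main}
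For every $\varepsilon>0$, infinitely many closed oriented smooth $4$-manifolds $X$ with $\chi(X)<3|\tau(X)|$ admit both
\begin{itemize}
\item[(i)] a Riemannian metric with $-4-\varepsilon\leq K\leq-1$, and
\item[(ii)] an Einstein metric of negative scalar curvature.
\end{itemize}
\end{theorem}

\noindent In particular, Ville's theorem fails for every pinching constant below $1/4$. The metrics in (i) and (ii) are constructed separately, and we do not claim that the Einstein metric is negatively curved.

The examples are hyperbolic counterparts of the Kuiper--Massey description of $S^4$ as $\mathbf{CP}^2$ modulo complex conjugation \cite{Kui74,Mas73}. Let $\Gamma\subset\mathsf{Isom}(\CH)$ be a cocompact lattice containing an anti-holomorphic involution $\iota$. One such lattice is generated by complex conjugation and the unitary group of $|z_1|^2+|z_2|^2-\sqrt2|z_3|^2$ over $\mathbf Z[\sqrt2,i]$. By residual finiteness and Selberg's lemma, $\Gamma$ has torsion-free normal subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ of finite index, contained in $\mathsf{PU}(2,1)$, with trivial intersection. The involution descends to $M_j:=\CH/\Gamma_j$, where it fixes a non-empty surface $\Sigma_j$. The quotient $X_j:=M_j/\iota$ is a smooth manifold. Theorem~\ref{thm:main} follows from the next statement.

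\begin{theorem}\label{thm:quotients}
With the orientation induced from $M_j$, we have $\tau(X_j)\to\infty$ and
\[
\chi(X_j)-3\tau(X_j)\ =\ 2\chi(\Sigma_j)\ <\ 0 .
\]
Given $\varepsilon>0$, for all large $j$ the manifold $X_j$ admits a metric with $-4-\varepsilon\leq K\leq-1$. It also admits an Einstein metric whose curvature operator is negative definite on one of the bundles $\Lambda^2_\pm$.
\end{theorem}

The complex hyperbolic metric on $X_j$ has cone angle $\pi$ along $\Sigma_j$, and the task is to open this angle to $2\pi$. Near $\Sigma_j$ this is a cohomogeneity-one problem for $\mathsf{SO}_0(2,1)$, with three distinct warping functions. We solve it by the method that Broder \cite{Bro26} used to classify closed cohomogeneity-one Einstein $4$-manifolds and to characterize Hitchin's orbifold metrics \cite{Hit96}. That method follows the signs of the connection coefficients of $\Lambda^2_\pm$ and, through the Bianchi identity, the eigenvalues of the curvature operator. There it yields uniqueness. Here the signs on $\Lambda_-^2$ drive a shooting argument, while those on $\Lambda^2_+$ determine the asymptotics and make the linearized Einstein operator positive (see Section~\ref{sec:einstein}). The same equations give the pinched metric (see Section~\ref{sec:pinched}). Both models are transplanted to $X_j$ in Section~\ref{sec:closed}.

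Several further ingredients come from earlier work. Inserting a cohomogeneity-one Einstein model into a long tube and then perturbing is the scheme of Anderson \cite{And06} and Fine--Premoselli \cite{FP20} (see also \cite{HJ24,GH25}); their models have an additional circle symmetry. Negativity of half of the curvature operator was identified as a rigidity condition by Fine--Krasnov--Singer \cite{FKS21}. The slow interpolation in Section~\ref{sec:pinched} goes back to Gromov--Thurston \cite{GT87}. Minemyer studied warped metrics around a real plane in $\CH$ \cite{Min18} and almost $1/4$-pinched metrics on branched covers along complex hypersurfaces \cite{Min23}.

\section{\textbf{Preliminaries}}\label{sec:prelim}

\noindent Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$ in formulas involving all three indices. The letters $c$ and $C$ denote positive constants that may change from line to line.

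\subsection{The complex hyperbolic plane modulo conjugation}
Let $\g_0$ be the metric on $\CH$ with $-4\leq K\leq-1$, so that $\Ric(\g_0)=-6\g_0$. Every anti-holomorphic isometric involution is conjugate to $\iota$, which fixes a totally geodesic Lagrangian plane $\Pi$. The stabilizer of $\Pi$ is $\mathsf N=\mathsf{Isom}(\Pi)\times\langle\iota\rangle$. Its identity component $\mathsf G=\mathsf{SO}_0(2,1)$ acts simply transitively on each positive level set of the distance $t$ from $\Pi$. Choose a left-invariant coframe on $\mathsf G$ with
\[
\dd\sigma_1=2\sigma_2\wedge\sigma_3,\qquad \dd\sigma_2=-2\sigma_3\wedge\sigma_1,\qquad \dd\sigma_3=-2\sigma_1\wedge\sigma_2 .
\]
We consider the \emph{diagonal} metrics
\begin{equation}\label{eqn:diagonal}
\g\ =\ \dd t^2+f_1(t)^2\sigma_1^2+f_2(t)^2\sigma_2^2+f_3(t)^2\sigma_3^2 .
\end{equation}
The Jacobi equation shows that $\g_0$ is diagonal, with
\begin{equation}\label{eqn:g0}
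(f_1,f_2,f_3)\ =\ (2\sinh t,\ 2\cosh t,\ 2\cosh 2t).
\end{equation}
The group $\mathsf N$ preserves each $\sigma_i$ up to sign, so it preserves every diagonal metric.

Set $Z:=\CH/\iota$. In normal polar coordinates about $\Pi$, the involution adds $\pi$ to the angle. Doubling the angle makes $Z$ a smooth $\mathbf R^2$-bundle over $\Pi$ with a smooth $\mathsf N$-action. The slice and isotropy representations of $\mathsf{SO}(2)$ are those of the $\mathsf{SO}(3)$-action on $S^4$. Hence, as in \cite[\S3.2]{Bro26}, the metric \eqref{eqn:diagonal} is smooth on $Z$ if
\begin{equation}\label{eqn:smooth}
f_1 \text{ is odd},\quad f_1'(0)=4,\quad f_2^2+f_3^2\text{ is even and positive},\quad f_3^2-f_2^2\text{ is odd}.
\end{equation}

\subsection{The connections on $\Lambda^2_\pm$}
Put $e^0:=\dd t$, $e^i:=f_i\sigma_i$, $L_i:=f_i'/f_i$, $S:=L_1+L_2+L_3$, and
\[
R_1:=-\frac{f_1}{f_2f_3},\qquad R_2:=\frac{f_2}{f_3f_1},\qquad R_3:=\frac{f_3}{f_1f_2},\qquad \rho:=-R_1 .
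\]
Then $\dd e^i=L_i\,e^0\wedge e^i-2R_i\,e^j\wedge e^k$ and
\begin{equation}\label{eqn:R}
R_i'\ =\ R_i(L_i-L_j-L_k).
\end{equation}
The computations of \cite[\S\S2.3--2.4]{Bro26} use only this structure equation, so they remain valid with $R_1<0$. In the frames $\Omega_i^\pm=e^0\wedge e^i\pm e^j\wedge e^k$, the connection coefficients of $\Lambda^2_+$ and $\Lambda^2_-$ are
\[
A_i\ :=\ L_i+R_j+R_k-R_i,\qquad B_i\ :=\ L_i-R_j-R_k+R_i .
\]
Define
\[
a_i\ :=\ 2R_iA_i-A_jA_k,\qquad b_i\ :=\ -2R_iB_i-B_jB_k .
\]
For any diagonal metric, the curvature operator $\mathfrak R$ preserves the span of $e^0\wedge e^i$ and $e^j\wedge e^k$, and acts there by
\begin{equation}\label{eqn:block}
\begin{pmatrix}-L_i'-L_i^2&\frac12(a_i-b_i)\\[2pt] \frac12(a_i-b_i)&\frac12(a_i+b_i)\end{pmatrix}.
\end{equation}
The metric is Einstein if and only if
\begin{equation}\label{eqn:A}
A_i'\ =\ (R_j+R_k-3R_i-A_i)A_i+A_jA_k .
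\end{equation}
In that case $a_i$ and $b_i$ are the eigenvalues of $\mathfrak R$ on $\Lambda^2_+$ and $\Lambda^2_-$, the Einstein constant is $\lambda=\sum a_i=\sum b_i$, and
\begin{align}
B_i'&=(3R_i-R_j-R_k-B_i)B_i+B_jB_k,\label{eqn:B}\\
a_i'&=-A_j(a_i-a_k)-A_k(a_i-a_j),\label{eqn:a}\\
b_i'&=-B_j(b_i-b_k)-B_k(b_i-b_j),\label{eqn:b}\\
(L_i-L_j)'+S(L_i-L_j)&=4(R_i-R_j)(R_i+R_j-R_k),\label{eqn:diff}\\
S'&=-\lambda-L_1^2-L_2^2-L_3^2.\label{eqn:S}
\end{align}
We regard \eqref{eqn:R} and \eqref{eqn:A} as a polynomial system in $(R,A)$ and call it the \emph{Einstein system}. Equations \eqref{eqn:B}--\eqref{eqn:S} are algebraic consequences of it, so they also hold when $R_1\equiv0$.

For $\g_0$ one finds $B=(0,0,3\tanh2t)$ and $a_1=a_2=a_3=-2$. Thus $\Omega_3^-$ is the K\"ahler form. The notation $\Lambda^2_\pm$ will always refer to the orientation opposite to the complex one.

\begin{lemma}\label{lem:signs}
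The following hold along a solution of the Einstein system.
\begin{itemize}
\item[(a)] Each open octant on which $A_1A_2A_3>0$ is forward invariant. The same is true for $B$.
\item[(b)] Where all $A_i$ are positive, $\max a_i$ is non-increasing, $\min a_i$ is non-decreasing, and
\[
\frac{\dd}{\dd t}\sum_i\Big(a_i-\frac\lambda3\Big)^2\ \leq\ -6\,(\min_i A_i)\sum_i\Big(a_i-\frac\lambda3\Big)^2 .
\]
The same is true for $B$ and $b$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eqn:A}, a positive integrating factor times $A_i$ has derivative of the same sign as $A_jA_k$. In the octants in question this is the sign of $A_i$, which gives (a). The monotonicity in (b) is immediate from \eqref{eqn:a}, and the derivative in (b) equals $-2\sum A_k(a_i-a_j)^2$. For $B$ and $b$, use \eqref{eqn:B} and \eqref{eqn:b}.
\end{proof}

\subsection{Solutions near the singular orbit}

\begin{lemma}\label{lem:local}
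For each $(\eta,v,\beta)\in\mathbf R^3$, the Einstein system has a solution for small $t>0$, depending continuously on the parameters, with
\begin{gather*}
R_1=-4\eta t+O(t^3),\qquad R_2=\frac1{4t}-\frac v4+O(t),\qquad R_3=\frac1{4t}+\frac v4+O(t),\\
A_1=\frac3{2t}+O(t),\qquad A_2,A_3=\beta t+O(t^2).
\end{gather*}
If $\eta>0$, it defines a smooth Einstein metric near $\Pi\subset Z$. If $\eta=0$, then $R_1\equiv0$. If $\beta=0$, then $A_2\equiv A_3\equiv0$. If $v=0$, then $R_2\equiv R_3$ and $A_2\equiv A_3$. The rescaled solution $\mu(R,A)(\mu t)$ has parameters $(\mu^2\eta,\mu v,\mu^2\beta)$.
\end{lemma}
\begin{proof}
Introduce unknowns $Y=(x,\phi,n,w,\beta_2,\beta_3)$ by
\[
f_1=t\phi,\quad R_1=-nf_1,\quad R_2=\frac{e^{-tw}}{f_1},\quad R_3=\frac{e^{tw}}{f_1},\quad A=\Big(\frac x{f_1},\,t\beta_2,\,t\beta_3\Big).
\]
The system becomes $tY'=\Phi(t,Y)$, where $\Phi$ is real analytic for $\phi>0$ and
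\[
\Phi(0,Y)=\Big(0,\ x-2-\phi,\ 0,\ \frac{(4-\phi)w}{\phi},\ \frac{x\beta_3-(2+\phi)\beta_2}{\phi},\ \frac{x\beta_2-(2+\phi)\beta_3}{\phi}\Big).
\]
This vanishes at $Y_0=(6,4,\eta,v,\beta,\beta)$, where its Jacobian has eigenvalues $0,-1,0,0,0,-3$. None is a positive integer. The existence theorem for singular initial value problems \cite[Theorem 4.7]{FH17} therefore gives a unique smooth solution with $Y(0)=Y_0$, continuous in $Y_0$.

The system is unchanged if we replace $t$ by $-t$ and interchange $\beta_2$ and $\beta_3$. By uniqueness, $x,\phi,n,w$ are even. When $\eta>0$ we have $f_2f_3=1/n$ and $f_3/f_2=e^{tw}$, so \eqref{eqn:smooth} holds. The remaining assertions also follow from uniqueness.
\end{proof}

\noindent For these solutions, as $t\to0$,
\begin{equation}\label{eqn:initial}
a\to(-12\eta,-\beta,-\beta),\qquad B=\Big(\frac1{2t},-v,v\Big)+O(t),\qquad b_1\to4\eta+v^2 .
\end{equation}
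In particular, $\lambda=-12\eta-2\beta$. If $\beta>0$, then all $A_i$ stay positive by Lemma~\ref{lem:signs}.

\section{\textbf{An Einstein metric on $\CH/\iota$}}\label{sec:einstein}

\begin{theorem}\label{thm:model}
There is a complete $\mathsf N$-invariant metric $\g_E$ on $Z$ with $\Ric(\g_E)=-6\g_E$ and $\mathfrak R|_{\Lambda_+^2}\leq-c<0$, such that for every $m\geq0$ and $t\geq1$,
\[
|\nabla^m(\g_E-\g_0)|_{\g_0}\ \leq\ C_m e^{-4t}.
\]
\end{theorem}

\begin{proof}
Consider the maximal solutions from Lemma~\ref{lem:local} with
\[
0\leq\beta\leq3,\qquad v\geq0,\qquad \eta=(3-\beta)/6 .
\]
They have $\lambda=-6$, $\rho\geq0$ and $A_i\geq0$. Write $u:=\frac12\log(R_3/R_2)$. Then $u'=L_3-L_2$, and \eqref{eqn:diff} gives
\begin{equation}\label{eqn:u}
u''+Su'\ =\ 4(R_3-R_2)(R_2+R_3+\rho).
\end{equation}
If $v=u'(0)>0$, it follows that $u'>0$ and $R_3>R_2$ for all $t>0$. Consequently,
\begin{equation}\label{eqn:B3}
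B_3\ =\ A_3+2(R_3-R_2+\rho)\ >\ 0 .
\end{equation}
Call $(\beta,v)$ \emph{trapped} if $v>0$ and $B_1>0>B_2$ on the whole interval of existence. Let $\mathcal T$ be the set of trapped parameters.

\medskip
\noindent\emph{Claim 1.} Some connected subset of $\mathcal T$ meets both $\{\beta=0\}$ and $\{\beta=3\}$.
\begin{proof}[Proof of Claim 1]
Let $\mathcal U_+$ and $\mathcal U_-$ be the sets of parameters for which $B$ at some time has signs $(+,+,+)$ and $(-,-,+)$, respectively. They are open, and they are disjoint by Lemma~\ref{lem:signs}(a).

If $v=0$, then $B_2=B_3=A_2+2\rho=(\beta+8\eta)t+O(t^2)$. Hence $\{v=0\}\subset\mathcal U_+$.

To treat large $v$, rescale to the parameters $(\eta/v^2,1,\beta/v^2)$. These tend to $(0,1,0)$ uniformly in $\beta$. The limiting solution has $R_1=A_2=A_3=0$ and $f_1A_1=6$, so that
\[
f_1'=6-2\cosh u,\qquad u'=\frac{4\sinh u}{f_1},\qquad f_1B=(6-4\cosh u,\,-4\sinh u,\,4\sinh u).
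\]
While $\cosh u\leq2$, we have $2t\leq f_1\leq4t$ and $u'\geq u/t$, whence $u\geq t$. This solution therefore reaches $\cosh u=2$, where $B$ has signs $(-,-,+)$. By continuity, $\{v=v_1\}\subset\mathcal U_-$ for some large $v_1$.

Suppose that $v>0$ and $(\beta,v)$ is not trapped. By \eqref{eqn:initial}, there is a first time at which $B_1B_2=0$. Only one factor vanishes there, because the locus $\{B_1=B_2=0\}$ is invariant in both time directions. By \eqref{eqn:B} and \eqref{eqn:B3}, either $B_2=0$ and $B_2'=B_1B_3>0$, or $B_1=0$ and $B_1'=B_2B_3<0$. Thus $(\beta,v)\in\mathcal U_+\cup\mathcal U_-$.

The complement of $\mathcal U_+\cup\mathcal U_-$ in $[0,3]\times[0,v_1]$ is therefore a compact subset of $\mathcal T$ that separates the bottom edge from the top edge. Such a set has a component meeting both vertical edges.
\end{proof}

\noindent\emph{Claim 2.} A trapped solution exists for all $t>0$ and is bounded on $[1,\infty)$. If $\beta>0$, then for $t\geq1$,
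\begin{equation}\label{eqn:bounds}
A_i\geq c,\qquad S\geq c,\qquad R_2\leq Ce^{-ct}.
\end{equation}
The constants are locally uniform on $\mathcal T\cap\{\beta>0\}$.
\begin{proof}[Proof of Claim 2]
We have
\[
S\ =\ B_1+A_2+A_3+R_2+R_3+3\rho,\qquad A_1\ =\ B_1+2(R_2+R_3+\rho),
\]
and every term on the right is non-negative. So $S$ controls all of $(R,A)$. By \eqref{eqn:S}, $S'\leq6-S^2/3$, and hence $S\leq3\sqrt2\coth(\sqrt2\,t)$. This proves the first assertion.

Let $\beta>0$. Lemma~\ref{lem:signs}(b) and \eqref{eqn:initial} give $a_i\leq0$. If $a_i$ vanished at a positive time, so would $a_i'$. Then \eqref{eqn:a} would force $a_j=a_k=0$, contradicting $\lambda=-6$. Thus $\max a_i\leq\max a_i(1)\leq-c$ for $t\geq1$. It follows that
\[
A_1A_3=2R_2A_2-a_2\geq c,\qquad A_1A_2=2R_3A_3-a_3\geq c .
\]
Since $A$ is bounded, each $A_i$ is bounded below, and hence so is $S$. The inequality $B_2<0$ reads
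\begin{equation}\label{eqn:B2}
2(R_3-R_2)\ >\ A_2+2\rho .
\end{equation}
So the right side of \eqref{eqn:u} is bounded below by a positive constant. As $S$ is bounded and $u'>0$, we obtain $u'\geq c$ for $t\geq2$. Therefore $R_2=R_3e^{-2u}\leq Ce^{-ct}$.
\end{proof}

\noindent Set $W:=L_1-L_2$. By \eqref{eqn:R} and \eqref{eqn:diff},
\begin{equation}\label{eqn:W}
\Big(\frac\rho{R_2}\Big)'=2W\frac\rho{R_2},\qquad W'+SW=4(\rho+R_2)(\rho+R_3-R_2)>0 .
\end{equation}
Since $W>0$ near $t=0$, it stays positive. Hence $\rho/R_2=f_1^2/f_2^2$ is non-decreasing along a trapped solution. Denote its limit by $q\in[0,\infty]$. For $\g_0$ the corresponding limit is $1$.

\medskip
\noindent\emph{Claim 3.} There is a trapped parameter with $q=1$ and $0<\beta<3$.
\begin{proof}[Proof of Claim 3]
If $\beta=3$, then $\rho\equiv0$ and $q=0$. If $\beta=0$, then $A_2=A_3=0$ and $-6=a_1=-2\rho A_1$, so $\rho\geq c$ for $t\geq1$. By \eqref{eqn:B2}, the end of the preceding proof still applies and gives $R_2\to0$. Hence $q=\infty$.

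The set $\{q>1\}$ is open in $\mathcal T$, by monotonicity and continuous dependence on the parameters. We show that $\{q<1\}$ is open as well. Take a trapped parameter with $q=q_0<1$, so that $\beta>0$. For nearby trapped parameters, and as long as $\rho\leq R_2$, equations \eqref{eqn:bounds} and \eqref{eqn:W} give $W\leq Ce^{-ct}$ for $t\geq1$, with uniform constants. During this time,
\[
\frac\rho{R_2}(t)\ \leq\ \frac\rho{R_2}(t_1)\exp(Ce^{-ct_1}),\qquad t\geq t_1\geq1 .
\]
Fix $t_1$ with $q_0\exp(Ce^{-ct_1})<1$. For sufficiently close parameters the right side is less than $1$. So the condition $\rho\leq R_2$ persists, and $q<1$.

The connected set in Claim 1 meets both open sets, so it contains a point with $q=1$.
\end{proof}

\noindent Fix such a parameter. By Lemma~\ref{lem:local} and Claim 2, it defines a complete Einstein metric on $Z$. Lemma~\ref{lem:signs}(b) gives
\[
a_i\ \leq\ -\min\{\beta,\,6-2\beta\}\ <\ 0 .
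\]

It remains to find the asymptotics. Write $\approx$ for equality up to an exponentially decaying error. We know that $0\leq\rho\leq R_2\approx0$. Lemma~\ref{lem:signs}(b) and \eqref{eqn:bounds} give $a_i\approx-2$. The formulas for $a_1$ and $a_2$ then yield $A_2A_3\approx2\approx A_1A_3$, so $A_1\approx A_2$. But
\[
A_1-A_2\ =\ B_1-B_2+4(R_2+\rho),\qquad B_1>0>B_2,
\]
and hence $B_1\approx B_2\approx0$. It follows that $A_1\approx A_2\approx2R_3$ and $R_3A_3\approx1$. Finally, $-2\approx a_3\approx2-4R_3^2$. We conclude that $(R,B)$ converges exponentially to the equilibrium $(0,0,1;\,0,0,3)$. So does the solution $(R^0,B^0)$ belonging to $\g_0$.

Since $R_2'/R_2\approx-2$, we may translate $t$ so that $e^{2t}R_2\to1$. As $q=1$, also $e^{2t}\rho\to1$. By \eqref{eqn:g0}, the same two limits hold for $\g_0$. The difference $D:=(R,B)-(R^0,B^0)$ satisfies $D'=(J+O(e^{-ct}))D$, where $J$ is the linearization at the equilibrium. In the variables $(R_1,R_2)$, $(B_1,B_2)$, $(R_3,B_3)$, the matrix $J$ is block lower triangular, with diagonal blocks
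\[
\begin{pmatrix}-2&0\\0&-2\end{pmatrix},\qquad\begin{pmatrix}-1&3\\3&-1\end{pmatrix},\qquad\begin{pmatrix}-3&1\\9&-3\end{pmatrix}.
\]
Its eigenvalues are $-2,-2,2,-4,0,-6$, and it is diagonalizable. Levinson's theorem \cite[Theorem 1.3.1]{Eas89} says that a non-zero solution of such a system has the form $e^{\mu t}(\xi+o(1))$, where $\xi\neq0$ and $J\xi=\mu\xi$. We have $\mu<0$ because $D\to0$. An eigenvector for $-2$ has a non-zero $(R_1,R_2)$-component, whereas that component of $D$ is $o(e^{-2t})$. Therefore $D=O(e^{-4t})$. Differentiating the system gives the same bound for all derivatives of $D$.

Let $f_i^0$ denote the functions \eqref{eqn:g0}. Each ratio $R_i/R_i^0$ tends to $1$, and $f_i^{-2}=|R_jR_k|$, so $f_i/f_i^0\to1$. Moreover, $\log(f_i/f_i^0)'$ is linear in $D$. Hence $\log(f_i/f_i^0)$ and all its derivatives are $O(e^{-4t})$. The translation of $t$ is realized near infinity by an $\mathsf N$-equivariant diffeomorphism of $Z$, and we let $\g_E$ be the pulled-back metric. The frame $e^0,\dots,e^3$ of $\g_0$ has bounded connection coefficients, with bounded derivatives, for $t\geq1$. The stated estimates follow.
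\end{proof}

\section{\textbf{An almost $1/4$-pinched metric on $\CH/\iota$}}\label{sec:pinched}

\begin{theorem}\label{thm:pinched}
For every $\varepsilon>0$, there is an $\mathsf N$-invariant metric $\g_\varepsilon$ on $Z$ with $-4-\varepsilon\leq K\leq-1+\varepsilon$ that equals $\g_0$ for all large $t$.
\end{theorem}

\begin{proof}
We start from the solution in Lemma~\ref{lem:local} with $(\eta,v,\beta)=(\frac14,0,3)$. It has $f_2=f_3$, and all $A_i$ and $B_i$ are positive. By \eqref{eqn:initial}, its initial eigenvalues are $a=(-3,-3,-3)$ and $b=(1,-5,-5)$. Lemma~\ref{lem:signs}(b) gives
\[
a_i\equiv-3,\qquad -5\leq b_i\leq1 .
\]
A sectional curvature of an Einstein $4$-manifold is the mean of $\langle\mathfrak R\omega_+,\omega_+\rangle$ and $\langle\mathfrak R\omega_-,\omega_-\rangle$ for suitable unit forms $\omega_\pm\in\Lambda^2_\pm$. Hence $-4\leq K\leq-1$.

This solution is an analogue of Pedersen's self-dual metrics \cite{Ped86}, and it can be written down. Put $z:=f_1A_1-2$ and $y:=f_2A_2$. Equation \eqref{eqn:A} says that $(f_iA_i)'=-f_ia_i$. Together with $a_i=-3$, this gives
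\[
z'=3f_1,\qquad y'=3f_2,\qquad zy=3f_1f_2,\qquad 3f_2^2=y^2+2z+4 .
\]
Thus $\dd(y^2)/\dd z=2(y^2+2z+4)/z$, with $y=0$ at $z=4$. So $y^2=\frac54z^2-4z-4$, and
\[
f_1^2=\frac{z(z-4)(5z+4)}{3(5z-8)},\qquad f_2^2=f_3^2=\frac{z(5z-8)}{12},\qquad z\geq4 .
\]
The solution therefore exists for all $t$. Each $\log f_i-\sqrt3\,t$ converges exponentially, its derivatives decay exponentially, and $R_i\to0$.

\medskip
\noindent\emph{Claim.} The operator \eqref{eqn:block} has sectional curvatures in $[-4,-1]$ if $L'=0$ and one of the following holds:
\begin{itemize}
\item[(I)] $R=0$ and $1\leq L_i\leq2$ for all $i$;
\item[(II)] $L=(1,1,2)$ and $R=(0,0,r)$ with $0\leq r\leq1$.
\end{itemize}
\begin{proof}[Proof of Claim]
In case (I), the operator is diagonal with entries $-L_i^2$ and $-L_jL_k$. In case (II), its blocks are
\[
\begin{pmatrix}-1&-r\\-r&r^2-2\end{pmatrix}\quad(i=1,2),\qquad\begin{pmatrix}-4&2r\\2r&-1-3r^2\end{pmatrix}\quad(i=3).
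\]
Adding the same number to all the off-diagonal entries adds a multiple of the Hodge star, which does not affect sectional curvature (cf. \cite{Tho71}). After adding $r$, every block is at most $-\mathrm{Id}$. After adding $-2r$ instead, every block is at least $-4\,\mathrm{Id}$.
\end{proof}

\noindent The operator \eqref{eqn:block} is polynomial in $(L,L',R)$. It therefore suffices to pass from the metric above to $\g_0$ while keeping $(L,L',R)$ within $O(\delta)$ of (I) or (II), for a small $\delta>0$. We do so on four successive intervals, far from $\Pi$.

First, cut off the decaying terms in $\log f_i$, so that $L_i\equiv\sqrt3$ and $|R_i|<\delta$.

Second, vary the $L_i$ inside $[1,2]$, with $|L_i'|\leq\delta$, until $f_1=f_2$ and $L=(1,1,2)$. This is possible on a long enough interval. Since $L_i\leq L_j+L_k$, no $|R_i|$ increases, by \eqref{eqn:R}.

Third, keep $L_1=L_2=1$ and set $L_3=2+\psi$. Here $\psi$ has compact support, $0\leq\psi\leq\delta$ and $|\psi'|\leq\delta$. Then $|R_1|$ and $R_2$ decrease, while $(\log R_3)'=\psi$. Choose $\int\psi$ so that $R_3$ increases to exactly $1$. After a translation of $t$, we now have $(f_1,f_2,f_3)=(e^t,e^t,e^{2t})$.

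Fourth, these functions agree with \eqref{eqn:g0} up to factors $1+O(e^{-2t})$, with derivatives. We interpolate between the two on a unit interval sufficiently far out. As before, the translation of $t$ is absorbed by an equivariant diffeomorphism.
\end{proof}

\section{\textbf{The closed quotients}}\label{sec:closed}

\noindent We return to $M_j$, $\Sigma_j$ and $X_j$. Let $r_j$ be half the injectivity radius of $M_j$. Since the $\Gamma_j$ are normal and have trivial intersection, $r_j\to\infty$. Let $G_j$ be the centralizer of $\iota$ in the finite group $\Gamma/\Gamma_j$. It acts on $M_j$ and on $X_j$. In this section, constants do not depend on $j$.

\subsection{The fixed surface}

\begin{lemma}\label{lem:tubes}
The following hold.
\begin{itemize}
\item[(a)] The $r_j$-neighborhoods in $X_j$ of the components of $\Sigma_j$ are disjoint. Each is a quotient of $\{t<r_j\}\subset Z$ by a subgroup of $\mathsf N$ acting freely on $\Pi$.
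\item[(b)] $\operatorname{Area}(\Sigma_j)\leq C|G_j|$.
\item[(c)] $\chi(X_j)-3\tau(X_j)=2\chi(\Sigma_j)<0$ and $\tau(X_j)\to\infty$.
\end{itemize}
\end{lemma}
\begin{proof}
As $\Gamma_j$ is torsion-free, the preimage of $\Sigma_j$ in $\CH$ is the union of the fixed planes of the involutions in the coset $\iota\Gamma_j$. Suppose that two distinct such planes are at distance $d$. The product of their involutions is a non-trivial element of $\Gamma_j$ that moves some point by $2d$. Hence $d\geq2r_j$, which gives (a).

The cocompact lattice $\Gamma$ has finitely many conjugacy classes of involutions, and the centralizer of each acts cocompactly on its fixed set. Any element of $\Gamma$ that conjugates one member of $\iota\Gamma_j$ to another projects into $G_j$. So $\Sigma_j/G_j$ has at most one component for each conjugacy class, and that component is the quotient of a fixed plane by its full centralizer in $\Gamma$. The area of $\Sigma_j/G_j$ is therefore bounded, and (b) follows.

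The surface $\Sigma_j$ is Lagrangian, so its normal Euler number is $-\chi(\Sigma_j)$. This holds whether or not it is orientable. The Euler characteristic of a branched double cover and the $G$-signature theorem \cite{AS68} give
\[
2\chi(X_j)=\chi(M_j)+\chi(\Sigma_j),\qquad 2\tau(X_j)=\tau(M_j)-\chi(\Sigma_j).
\]
Now $\chi(M_j)=3\tau(M_j)\to\infty$, and $\chi(\Sigma_j)<0$ because $\Sigma_j$ is a non-empty closed hyperbolic surface. This proves (c).
\end{proof}

\subsection{The linearized Einstein operator}
On symmetric $2$-tensors, let $\mathcal P:=\nabla^*\nabla-2\mathring{\mathfrak R}$, where $\mathring{\mathfrak R}$ is the usual action of the curvature tensor, normalized by $\mathring{\mathfrak R}\g=\Ric(\g)$. The next estimate is a form of the chiral Bochner argument in \cite{Biq13,FKS21}.

\begin{lemma}\label{lem:coercive}
Let $(X^4,\g)$ be closed and oriented. Suppose that the $\Lambda_+^2$-diagonal block $\mathfrak R_+$ of the curvature operator satisfies $\mathfrak R_+\leq-\kappa$, where $0<\kappa\leq6$. Then, for a universal constant $C$,
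\[
\int_X\langle\mathcal Ph,h\rangle\ \geq\ \big(2\kappa-C\sup|\Ric(\g)+6\g|\big)\int_X|h|^2 .
\]
\end{lemma}
\begin{proof}
We compute modulo zeroth-order terms bounded by a multiple of $|\Ric(\g)+6\g|$. The operator preserves the splitting into pure-trace and trace-free tensors, and on the former it is $\nabla^*\nabla+12$.

Identify trace-free tensors with sections of $\Lambda^2_+\otimes\Lambda^2_-$, and let $s$ be the scalar curvature. On this bundle, $\mathring{\mathfrak R}=\mathcal W^++\mathcal W^--\frac s{12}$. View a section as an anti-self-dual $2$-form with values in $\Lambda^2_+$. The anti-self-dual part of the curvature of $\Lambda_+^2$ is the trace-free Ricci tensor. Hence the Weitzenb\"ock formula for the twisted Hodge Laplacian reads
\[
\dd_\nabla\dd_\nabla^*+\dd_\nabla^*\dd_\nabla\ =\ \nabla^*\nabla-2\mathcal W^-+\tfrac s3 .
\]
Subtracting, we find $\mathcal P=\dd_\nabla\dd_\nabla^*+\dd_\nabla^*\dd_\nabla-2\mathfrak R_+$. Integration gives the estimate.
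\end{proof}

\subsection{Proof of Theorem~\ref{thm:quotients}}
The statements about $\chi$ and $\tau$ are Lemma~\ref{lem:tubes}(c). For large $j$, the metric $\g_\varepsilon$ of Theorem~\ref{thm:pinched} equals $\g_0$ on $\{t\geq r_j-1\}$. By Lemma~\ref{lem:tubes}(a), it descends to the tubes about $\Sigma_j$ and extends by $\g_0$ to a smooth metric on $X_j$. Taking $\varepsilon$ smaller and rescaling gives the required pinching.

For the Einstein metric, fix a smooth cutoff $\theta:\mathbf R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Define
\[
\hat\g_j\ :=\ \g_0+\theta(t-r_j)(\g_E-\g_0)
\]
on the tubes, and $\hat\g_j:=\g_0$ elsewhere. These are smooth $G_j$-invariant metrics on $X_j$. Their curvature and its derivatives are uniformly bounded, and their injectivity radii are uniformly bounded below. They are uniformly bi-Lipschitz to the quotient metric of $M_j$. By Theorem~\ref{thm:model} and the identity $\mathfrak R_+(\g_0)=-2$, they satisfy $\mathfrak R_+\leq-\kappa$ for a fixed $\kappa>0$ and all large $j$.

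On $G_j$-invariant symmetric $2$-tensors, use the norms
\[
\|h\|_2:=\|h\|_{C^{2,1/2}}+|G_j|^{-1/2}\|h\|_{H^2},\qquad \|h\|_0:=\|h\|_{C^{0,1/2}}+|G_j|^{-1/2}\|h\|_{L^2}.
\]
The error $E_j:=\Ric(\hat\g_j)+6\hat\g_j$ is supported where $r_j-2\leq t\leq r_j-1$, and its $C^1$-norm is at most $Ce^{-4r_j}$. By \eqref{eqn:g0} and Lemma~\ref{lem:tubes}(b), this region has volume at most $C|G_j|e^{4r_j}$. Therefore
\begin{equation}\label{eqn:error}
\|E_j\|_0\ \leq\ Ce^{-2r_j}.
\end{equation}

Consider the Einstein operator in Bianchi gauge (see, e.g., \cite{Biq00,And06}),
\[
\mathcal F(h)\ :=\ \Ric(\hat\g_j+h)+6(\hat\g_j+h)+\delta^*_{\hat\g_j+h}\,\omega(h),\qquad \omega(h):=\delta_{\hat\g_j}h+\tfrac12\dd\operatorname{tr}_{\hat\g_j}h .
\]
It preserves $G_j$-invariance, and $\mathcal F(0)=E_j$. Its linearization at $0$ is the self-adjoint elliptic operator
\[
\mathcal Lh\ =\ \tfrac12\mathcal Ph+\tfrac12(E_j\circ h+h\circ E_j).
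\]

\medskip
\noindent\emph{Claim.} For large $j$, the operator $\mathcal L$ is invertible on invariant tensors, and $\|h\|_2\leq C\|\mathcal Lh\|_0$.
\begin{proof}[Proof of Claim]
Lemma~\ref{lem:coercive} gives $\mathcal L\geq\kappa/2$ for large $j$. So $\mathcal L$ is invertible, and its inverse preserves invariance. Bounded geometry then yields $\|h\|_{H^2}\leq C\|\mathcal Lh\|_{L^2}$.

The number of elements of $\Gamma$ that move a given point of $\CH$ by at most a fixed distance is bounded independently of the point. Hence the $|G_j|$ translates of any unit ball $U\subset X_j$ overlap with bounded multiplicity. For invariant $h$, this implies
\[
\|h\|_{L^2(U)}\ \leq\ C|G_j|^{-1/2}\|h\|_{L^2(X_j)}\ \leq\ C\|\mathcal Lh\|_0 .
\]
The interior Schauder estimates now bound $\|h\|_{C^{2,1/2}}$ by $C\|\mathcal Lh\|_0$.
\end{proof}

\noindent Write $\mathcal F(h)=E_j+\mathcal Lh+Q(h)$. The remainder is a smooth function of $(h,\nabla h,\nabla^2h)$ that vanishes to second order at $0$, with uniformly bounded coefficients. For $h$ and $h'$ in a fixed small ball, it therefore satisfies
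\[
\|Q(h)-Q(h')\|_0\ \leq\ C(\|h\|_2+\|h'\|_2)\,\|h-h'\|_2 .
\]
By \eqref{eqn:error} and the Claim, for large $j$ the map $h\mapsto-\mathcal L^{-1}(E_j+Q(h))$ is a contraction of a ball of radius $Ce^{-2r_j}$. Its fixed point $h_j$ solves $\mathcal F(h_j)=0$ and is smooth by elliptic regularity.

Set $\g_j:=\hat\g_j+h_j$. Since $h_j\to0$ in $C^2$, we have $\Ric(\g_j)<0$ and $\mathfrak R_+(\g_j)<0$ for large $j$. Applying the Bianchi operator of $\g_j$ to the equation $\mathcal F(h_j)=0$ gives
\[
(\nabla^*\nabla-\Ric(\g_j))\,\omega(h_j)\ =\ 0 .
\]
Hence $\omega(h_j)=0$, and $\Ric(\g_j)=-6\g_j$. This proves Theorem~\ref{thm:quotients}, and with it Theorem~\ref{thm:main}. \qed

\begin{remark}
By Lemma~\ref{lem:coercive}, the metrics $\g_j$ are strictly linearly stable, and so is their lift to any finite cover. Moreover, for large $j$ no finite cover of $X_j$ has a symplectic form inducing the orientation with $\tau>0$. Indeed, such a cover is Einstein with $b^+\geq\tau>1$, so the theorems of Taubes \cite{Tau94} and LeBrun \cite{LeB95} would give $\chi\geq3\tau$.
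\end{remark}

\noindent Our method does not decide whether the two conclusions of Theorem~\ref{thm:main} can hold for a single metric.

\begin{question}
Does \eqref{eqn:MY} hold for every closed oriented $4$-manifold that carries an Einstein metric of negative sectional curvature?
\end{question}

\end{document}
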